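\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathpazo,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theoremstar}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fg}{\mathfrak{g}}
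\newcommand{\fP}{\mathfrak{P}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Trd}{Trd}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Spec}{Spec}

\title{The diameter of congruence quotients of quaternionic lattices,\\ up to an additive constant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix an odd prime power $q$ larger than an absolute constant.
We show that Morgenstern's $(q+1)$-regular Ramanujan graph $X$ with irreducible modulus has diameter $\frac43\log_q|X|+O(1)$.
For these $q$, this proves a conjecture of Sardari and Zargar, and removes the $\varepsilon$ from its statement.
We also show that every vertex at nearly maximal distance from the identity is the reduction of a quaternion of small norm.
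The upper bounds hold for two families of quaternionic lattices over $\FF_q(t)$ acting regularly on products of trees.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Review of known results}

A \textbf{BMW group} is a group of factor-preserving automorphisms of a product of regular trees which acts regularly on the vertices.
The first arithmetic examples were built for the sake of their congruence quotients, whose Cayley graphs are Ramanujan.
They are due to Lubotzky, Phillips and Sarnak \cite{LPS} and to Margulis over $\mathbb Q$, and to Morgenstern \cite{Mor} over $\FF_q(t)$.
Stix and Vdovina \cite{SV}, and then Rungtanapirom, Stix and Vdovina \cite{RSV}, extended Morgenstern's lattice to products of trees and obtained Ramanujan cube complexes.
Vast \cite{Vast} recently placed these constructions in a common framework.
Over $\FF_q(t)$ he describes two families, attached to the algebras ramified at $\infty$ and at a prime $f$ of degree $1$ or $2$.
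The first contains Morgenstern's lattice, and the second is new.

The diameter of the quotients is not determined by their spectrum.
A $(q+1)$-regular Ramanujan graph $X$ satisfies
\[\log_q|X|-O(1)\le \diam X\le 2\log_q|X|+O(1),\]
and to our knowledge the factor $2$ is the best unconditional one in the literature for the graphs above.
Sardari \cite{Sar} proved the lower bound $\frac43\log_q|X|-O(1)$ for the bipartite graphs of \cite{LPS}, and found numerically that $\frac43$ should be the right factor.
The same exponent occurs in Sarnak's covering problem for the three-sphere \cite{Sarnak,BKS}, where it is forced by large holes around rational points.

Sardari and Zargar \cite[Conjecture 1.1]{SZ} conjectured that Morgenstern's graphs, for odd $q$ and irreducible modulus, satisfy
\[\diam X\le\left(\tfrac43+\varepsilon\right)\log_q|X|+O_\varepsilon(1)\qquad\text{for every }\varepsilon>0.\]
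They deduced this from a twisted Linnik--Selberg conjecture on sums of Kloosterman sums.
For $q\equiv3\bmod4$, they also gave infinite families for which $\frac43$ cannot be lowered.

\subsection{Main results and content of the paper}

We prove that conjecture for every sufficiently large odd $q$, with $\varepsilon=0$.
In the following statements, $q_0$ and $\eta>0$ are absolute constants, and $q\ge q_0$ is odd and fixed.

\begin{theoremstar}[Theorem \ref{thm:morg}]
There is a constant $C$ such that, for every irreducible modulus $g$, Morgenstern's graph $X_g$ satisfies
\[4\deg g\le\diam X_g\le4\deg g+C.\]
In particular, $\diam X_g=\frac43\log_q|X_g|+O(1)$.
\end{theoremstar}

We can also locate the distant vertices.
Let $\Gamma$ be a BMW group in either of the two families, acting on any number of trees.
Give each edge of the tree at a prime $p$ the length $\deg p$.
The \textbf{height} $\mu(\lambda)$ of $\lambda\in\PGL_2(\FF_q[t]/g)$ is the least degree of the norm of a non-zero integral quaternion proportional to $\lambda$ modulo $g$.

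\begin{theoremstar}[Theorem \ref{thm:lattices}]
There is a constant $C$ such that, for $g$ irreducible of degree $m$, every $\lambda$ in the reduction of $\Gamma$ modulo $g$ lifts to an element of $\Gamma$ of length at most
\[4m-\min(\mu(\lambda),\eta m)+C.\]
\end{theoremstar}

Both upper bounds come from a strong approximation theorem (Theorem \ref{thm:main}) for the equation $\Nrd(x)=N$ with $x\equiv\lambda$ modulo $g$.
Its proof depends on the height of $\lambda$.
After the preliminaries of Section \ref{sec:prelim}, we treat small heights in Section \ref{sec:small}.
There, a short representative of $\lambda$ reduces the problem to a ternary form of small level, which we handle as in Duke's theorem \cite{Duke,CU,AT}, through Waldspurger's formula.

For large heights, we view the solutions as the points of a projective variety, and we let $\lambda$ vary.
Section \ref{sec:family} gives a criterion for this family to be locally trivial.
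Section \ref{sec:dim}, the core of the paper, shows that the locus where the criterion fails has codimension proportional to $m$, apart from two pieces which are exchanged by Frobenius.
In Section \ref{sec:large} we deduce that the number of solutions hardly depends on $\lambda$, and the Ramanujan bound then shows that it is positive.
The applications are in Section \ref{sec:examples}.

The use of vanishing cycles to count points for large fixed $q$ follows Katz \cite{HK} and Sawin \cite{Sawin}.
That method loses an exponential factor, which usually costs an $\varepsilon$ depending on $q$.
We avoid this cost by using it only for heights proportional to $m$, where we have a power saving to spare.
Our proof of local triviality is modelled on the regluing arguments of Braverman and Gaitsgory \cite{BG}.

We have not computed $q_0$.
Small $q$, even $q$ and the graphs of \cite{LPS} are not covered.

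\subsection*{AI statement}
This paper was written by an AI system.

\section{Preliminaries}\label{sec:prelim}

\subsection{Quaternion algebras and orders}

Let $q$ be odd, $R=\FF_q[t]$, $K=\FF_q(t)$ and $k=\overline{\FF}_q$.
Let $f\in R$ be monic irreducible of degree $1$ or $2$.
Let $B$ be the quaternion algebra over $K$ ramified at $\infty$ and $f$, and let $O$ be a maximal order.
Then $O$ has class number one, and $O^\times$ is $\FF_{q^2}^\times$ or $\FF_q^\times$ according as $\deg f$ is $1$ or $2$ (cf.\ \cite[Section 6]{Vast}).
Bounds written $O(1)$ or $\ll$, and the phrase ``for large $m$'', may depend on $q$ and $O$.
\textbf{Absolute} constants do not.

We write $\bar x$ for the conjugate of $x$, and a superscript $0$ for the elements of trace zero; thus $O=R\oplus O^0$.
If $\fP$ is the two-sided prime above $f$, the dual of $O$ for the trace form is $\fP^{-1}$ (cf.\ \cite[Section 16.8]{Voight}).

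Put $\|x\|=\deg\Nrd(x)$, which is minus a valuation on $B$.
Let $B_{\le n}=\{x:\|x\|\le n\}$ and $O_{\le n}=O\cap B_{\le n}$.
The space $O_{\le n}$ has dimension $2n+O(1)$, and $O_\infty=B_{\le0}$ is an order over the local ring of $\PP^1$ at $\infty$.
For odd $\nu$, tensoring all these objects with $\FF_{q^\nu}$ gives the corresponding objects over $\FF_{q^\nu}(t)$.

A subscript $k$ denotes the tensor product with $k$.
The filtration defines $\|x\|$ on $B_k$, and Frobenius preserves it.
We fix an identification $B_k=M_2(k(t))$ under which $O_k$ is an Eichler order of level $f$, so that $fM_2(k[t])\subseteq O_k\subseteq M_2(k[t])$.
The degree of a vector or a matrix is the largest degree of an entry.
One has $\|x\|=2\deg x+O(1)$.

\subsection{Heights and matched pairs}

For $v,u\in k[t]^2$, write $[v,u]$ for their determinant and $u^\perp$ for the linear form $[u,\cdot\,]$.
A matrix of rank one in $M_2(k[t])$ has the form $y=c\,vu^\perp$, where $c\in k[t]$ and $v,u$ are primitive vectors spanning its image and its kernel.
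For any matrix $\lambda$, one has $\Trd(y\bar\lambda)=c\,[\lambda u,v]$.

A submodule of finite codimension in $k[t]^r$ has a \textbf{reduced basis}.
Its degrees $\kappa_1\le\dots\le\kappa_r$ add up to the codimension.
The vectors of degree at most $b$ are spanned by the multiples of degree at most $b$ of the basis vectors, and so form a space of dimension $\sum_i(b+1-\kappa_i)_+$.

Let $g\in k[t]$ be squarefree of degree $m$, and let $\lambda\in\GL_2(k[t]/g)$.
Let $h(\lambda)$ be the least degree of a non-zero $x\in M_2(k[t])$ with $x\equiv c\lambda\bmod g$ for some $c\in k[t]$.
Thus $h(\bar\lambda)=h(\lambda)\le m$.
For a divisor $g_1$ of $g$, a pair $(v,u)$ of primitive vectors is \textbf{matched modulo $g_1$} if $[v,\lambda u]\equiv0\bmod g_1$.
Equivalently, $\lambda u\equiv sv\bmod g_1$ for a unit $s$ of $k[t]/g_1$.

\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(1)] If $y_1,y_2,y_3\in M_2(k[t])$ are independent over $k(t)$ and $\Trd(y_i\bar\lambda)\equiv0\bmod g$, then $h(\lambda)\le\sum_i\deg y_i$.
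\item[(2)] The pairs matched modulo $g_1$ with $\deg v=a$ and $\deg u=b$ form a set of dimension at most $2a+(2b-\deg g_1)_++4$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The $3\times3$ minors of the $y_i$ define a non-zero matrix $x$ orthogonal to them for the trace form, of degree at most $\sum\deg y_i$.
At each root of $g$, the $y_i$ lie in the hyperplane orthogonal to $\lambda$, so $x$ is a multiple of $\lambda$ there.

(2) For fixed $v$, the vector $u$ lies in a submodule of codimension $\deg g_1$.
If $b\ge\kappa_2$, it ranges over a space of dimension $2b+2-\deg g_1$.
Otherwise it is a multiple of the first basis vector, and primitivity determines it up to a constant.
\end{proof}

\subsection{The counting problem}

From now on, $g\in R$ is monic irreducible of degree $m\ge3$, and $\fm=gf$.
Let $N\in R$ be prime to $\fm$, of degree $n$.
Let $Y$ be the $\FF_q$-variety of elements $\lambda\in O/\fm O$ with $\Nrd(\lambda)\equiv N\bmod\fm$.
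Over $k$, it is the product of a copy of $\SL_2$ for each root of $g$ and a copy of $\Gm\times\A^2$ for each root of $f$.
It is therefore smooth and geometrically connected, and $|Y(\FF_q)|=q^{3m+O(1)}$.
For odd $\nu$ and $\lambda\in Y(\FF_{q^\nu})$, put
\[r_\nu(\lambda)=\#\{x\in O\otimes\FF_{q^\nu}:\Nrd(x)=N,\ x\equiv\lambda\bmod\fm\}.\]

The \textbf{height} $\mu(\lambda)$ of $\lambda\in Y(k)$ is the least value of $\|x\|$ for non-zero $x\in O_k$ congruent modulo $g$ to a scalar multiple of $\lambda$.
Thus $\mu(\lambda)=2h(\lambda)+O(1)$.
If $\lambda\in Y(\FF_q)$, the minimum is attained in $O$, because the condition on $x$ is linear and defined over $\FF_q$.

By Jacquet--Langlands \cite{JL} and Drinfeld \cite{Dri}, an infinite-dimensional unitary automorphic representation of $B^\times$ transfers to a cuspidal representation of $\GL_2$ which is tempered at every place.

\begin{lemma}\label{lem:variance}
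For odd $\nu$, there is a real number $\rho_\nu$ such that
\[\sum_{\lambda\in Y(\FF_{q^\nu})}|r_\nu(\lambda)-\rho_\nu|^2\le4^nq^{\nu(n+2)}.\]
Moreover, $\rho_1\gg q^{n-3m}$.
\end{lemma}

\begin{proof}
Extend scalars to $F=\FF_{q^\nu}$, and let $Q=(O/\fm O)^\times$, which contains $O^\times$.
By class number one, the functions on $O^\times\backslash Q$ are the automorphic forms of level $\fm$ which are invariant at $\infty$.
The one-dimensional representations span the functions which factor through $\Nrd:Q\to(R/\fm)^\times/F^\times$.

Let $\mathcal M=\{x\in O:\Nrd(x)\in F^\times N\}$.
The Hecke operator $T\psi(w)=\sum_{x\in O^\times\backslash\mathcal M}\psi(xw)$ has norm at most $2^nq^{\nu n/2}$ on the orthogonal complement of these functions, by temperedness.
Let $\psi$ be the indicator function of $O^\times$.
Its squared norm is at most $q^{2\nu}$, and $T\psi(\lambda^{-1})=r_\nu(\lambda)$.
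The component of $T\psi$ along the one-dimensional representations takes at every such $\lambda^{-1}$ the value
\[\rho_\nu=\frac{|O^\times\backslash\mathcal M|\,|O^\times|}{|F^\times|\,|Y(F)|}.\]
Finally, $|O^\times\backslash\mathcal M|$ is the number of left ideals of norm $N$, which is at least $q^{\nu n}$.
\end{proof}

\subsection{Results from algebraic geometry}

Cohomology is geometric, with coefficients in $\Ql$, where $\ell\nmid q$.
Besides the trace formula, we use the following results.

\begin{enumerate}
\item[(G1)] If $\pi$ is a proper morphism of $\FF_q$-varieties, then $R^i\pi_*\Ql$ is mixed of weights at most $i$.
On a smooth variety, the irreducible constituents of a mixed lisse sheaf are pure, and a lisse sheaf which is pure on a dense open set is pure \cite{Del}.
Removing a closed set of codimension at least $2$ from a smooth variety does not change its fundamental group (Zariski--Nagata).
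\item[(G2)] A subvariety of $\A^a$ defined by $b$ equations of degree at most $2$ has compactly supported Betti numbers of sum at most $3\cdot4^{a+b}$ \cite[Theorem 12]{Katz}.
\item[(G3)] For a proper scheme over a henselian trait, with special fibre $X_s$ and geometric generic fibre $X_\xi$, there is a Galois-equivariant exact sequence
\[\cdots\to H^i(X_s)\to H^i(X_\xi)\to H^i(X_s,R\Phi)\to H^{i+1}(X_s)\to\cdots.\]
The complex $R\Phi$ vanishes where the scheme is locally acyclic.
If the fibres have dimension at most $d_0$, then $R\Phi[d_0]$ is semiperverse \cite[Corollaire 4.6]{Ill}.
Hence $H^i(\Sigma',R\Phi)=0$ whenever $\Sigma'\subseteq X_s$ is closed and $i>d_0+\dim\Sigma'$.
\item[(G4)] Two $k$-points of $Y_k$-schemes of finite type, whose complete local rings are isomorphic over $Y_k$, have a common \'etale neighbourhood over $Y_k$ \cite[Corollary 2.6]{Artin}.
A projection $X\times Y_k\to Y_k$ is universally locally acyclic \cite[Th.\ finitude, 2.16]{SGA}.
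\item[(G5)] A hyperplane section of an irreducible projective variety of dimension $w$ stays connected after removing any closed subset of dimension less than $w-2$ (Grothendieck; see \cite[Section 3.1]{FOV}).
\end{enumerate}

\section{Residue classes of small height}\label{sec:small}

\begin{proposition}\label{prop:small}
Let $q$ exceed a suitable absolute constant.
There is a constant $C$ such that $r_1(\lambda)>0$ whenever $m\ge C$, $\mu(\lambda)\le m/4$ and $4m-\mu(\lambda)+C\le n\le5m$.
\end{proposition}

\subsection{Reduction to a ternary form}

Write $\mu=\mu(\lambda)$.
Choose $x_0\in O$ with $\|x_0\|=\mu$ and $x_0\equiv c\lambda\bmod g$, and let $M=\Nrd(x_0)$.
Since $\mu<m$, both $M$ and $c$ are prime to $g$.
By minimality, $x_0$ is not divisible by a non-constant polynomial.
In particular, $f^2\nmid M$.
We look for a solution $x$ with
\[x\bar x_0=a+gy,\qquad a\in R,\quad y\in O^0.\]

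In the next lemma, $w$ is $f$ or $\infty$, $O_w$ is the maximal order of the completion $B_w$, $\varpi$ is a uniformizer of $K_w$, and $|z|=|\Nrd z|_w^{1/2}$.

\begin{lemma}\label{lem:ball}
There is $c_0>0$ such that, for every $z_1\in B_w^\times$, some ball in $K_w$ of radius at least $c_0|z_1|$ has the following property.
Each $a$ in the ball satisfies $|\Nrd(z_1)-a^2|_w\ge c_0|z_1|^2$, and $2a=\Trd(z)$ for some $z\in(1+\varpi O_w)z_1$ with $\Nrd(z)=\Nrd(z_1)$.
\end{lemma}

\begin{proof}
The open coset $(1+\varpi O_w)z_1$ contains a non-central element with the same norm as $z_1$.
At that element, $(\Nrd,\Trd)$ is a submersion and $4\Nrd-\Trd^2\ne0$.
This gives a constant which works in a neighbourhood of $z_1$.
One concludes by scaling, as $B_w^\times/K_w^\times$ is compact.
\end{proof}

Apply the lemma to $z_1=x_1\bar x_0$, where $x_1\in B_w$ has norm $N$, and lifts $\lambda$ modulo $f$ if $w=f$.
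The ball at $f$ contains a residue class modulo $f^{O(1)}$, and the ball at $\infty$ has radius $\gg q^{(n+\mu)/2}$.
Since $(cN)^2\equiv NM\bmod g$, there is a square root of $NM$ modulo $g^2$ which lifts $cN$.
If $C$ is large, then $(n+\mu)/2\ge2m+C/2$ allows us to choose $a\in R$ in both balls and in that class modulo $g^2$.
The polynomial $D=(NM-a^2)/g^2$ then satisfies
\begin{equation}\label{eq:D}
2m-O(1)\le\deg D\le4m,\qquad v_f(D)=O(1).
\end{equation}
It now suffices to find $y\in O^0$ with $\Nrd(y)=D$, such that $x=(a+gy)\bar x_0^{-1}$ lies in $O$ and is congruent to $\lambda$ modulo $f$.
Indeed, $\Nrd(x)=N$, and $x\equiv ax_0/M\equiv\lambda\bmod g$.

This problem has a local solution $y_v$ at every place $v$.
At $f$ and $\infty$, it is given by Lemma \ref{lem:ball}.
At a place $v\ne f$ dividing $M$, the ideal $O_v\bar x_0$ consists, in a suitable basis, of the matrices whose first column is divisible by $M$.
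There we take $a+gy_v=\left(\begin{smallmatrix}0&1\\-NM&2a\end{smallmatrix}\right)$.
Elsewhere we take $y_v=\left(\begin{smallmatrix}0&1\\-D&0\end{smallmatrix}\right)$.
Thus $y_v$ is primitive for all $v\ne f,\infty$.

By Hasse--Minkowski, some $y_1\in B^0$ has norm $D$.
Let $E=K(y_1)$, and let $T=E^\times/K^\times$, a torus in $G=\PGL_1(B)$.
We may replace $y_v$ by $y_1$ at almost all places.
Then there is an ad\`ele $b\in G(\A_K)$ with $b_v^{-1}y_1b_v=y_v$ for all $v$.

Let $U^{\max}$ be the product of $G(K_\infty)$ and the images of the groups $O_v^\times$.
Let $U\leqslant U^{\max}$ be obtained by using $1+fO_f$ at $f$, and $O_v^\times\cap x_0O_v^\times x_0^{-1}$ at the other places dividing $M$.
Its index $I$ satisfies $I\ll(2q)^\mu$.
Conjugation by $U$ preserves the local solutions.
If $\tau b\in\gamma U$ for some $\tau\in T(\A_K)$ and $\gamma\in G(K)$, then $y=\gamma^{-1}y_1\gamma$ is therefore a global solution.

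\subsection{Toric periods}

Write $[T]=T(K)\backslash T(\A_K)$ and $[G]=G(K)\backslash G(\A_K)$.
For a function $\psi$ on $[G]$, let $P(\psi)$ be the average of $\psi(\tau b)$ over $\tau\in[T]$.
Norms are taken for the probability measure on $[G]$.

\begin{lemma}\label{lem:period}
Let $\psi=\otimes\psi_v$ be a $U$-invariant unit vector in an infinite-dimensional automorphic representation $\pi$ of $G$.
Then $|P(\psi)|^2\ll C_1^m\,I\,q^{-m}$, where $C_1$ is absolute.
\end{lemma}

\begin{proof}
Let $\chi$ be the quadratic character attached to $E$, and take the $\psi_v$ of norm $1$.
Waldspurger's formula (\cite{Wal}, and \cite{CW} over function fields) states that, for any product Haar measure on $T(\A_K)$,
\[|P(\psi)|^2=c_K\,\frac{L(\frac12,\pi)L(\frac12,\pi\otimes\chi)}{\vol([T])\,L(1,\chi)L(1,\pi,\Ad)}\prod_v\alpha_v,\]
where $c_K$ depends only on $K$, and
\[\alpha_v=\frac{L(1,\chi_v)L(1,\pi_v,\Ad)}{\zeta_v(2)L(\frac12,\pi_v)L(\frac12,\pi_v\otimes\chi_v)}\int_{T(K_v)}\langle\pi_v(b_v^{-1}\tau b_v)\psi_v,\psi_v\rangle\,d\tau.\]
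At $f$ and $\infty$ we give $T(K_v)$ volume $1$.
Elsewhere we give volume $1$ to the stabiliser in $T(K_v)$ of the vertex $o_v=b_vO_vb_v^{-1}$ of the Bruhat--Tits tree.
Then $\alpha_v=1$ outside the $O(m)$ places dividing $DMf\infty$.
In this proof, the constant implied in $O(m)$ is absolute, and we may assume $m$ large.

By temperedness, the ratio of local $L$-factors is absolutely bounded.
So is the integral at $f$ and $\infty$.
At any other place, with residue field of order $q_v$, the matrix coefficient is at most $[U_v^{\max}:U_v](1+j)q_v^{-j/2}$ in absolute value, where $j$ is the distance from $o_v$ to $\tau o_v$ \cite{CHH}.
As $y_v$ is primitive, $o_v$ lies at distance $c_v=\lfloor v(D)/2\rfloor$ from the vertex, edge or line formed by the orders containing the integers of $E_v$.
The orbit of $o_v$ thus has at most $q_v^{j/2}$ points at distance $j\le2c_v$ from $o_v$, and at most $2q_v^{c_v}$ points at each larger distance.
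Hence $\alpha_v$ is at most an absolute multiple of $[U_v^{\max}:U_v](1+c_v)^2$, and $\prod\alpha_v\le2^{O(m)}I$.

The representation $\pi$ transfers to the Steinberg representation at $\infty$, so it is not dihedral.
All the conductors involved have degree $O(m)$.
By \cite{Dri,Del}, the global $L$-functions are then polynomials in $q^{-s}$ of degree $O(m)$ satisfying the Riemann hypothesis.
The only exception is $L(s,\chi)$ when $E=\FF_{q^2}(t)$, and in that case $L(1,\chi)$ depends only on $q$.
The quotient of the global $L$-values is therefore $\ll2^{O(m)}$.

Finally, $\vol([T])$ is $\gg$ the class number of the order in $E$ which is maximal at $f$ and equal to $R[y_1]$ elsewhere.
Use the formula for the class number of an order in terms of its conductor, together with Weil's lower bound $(\sqrt q-1)^{2\,\mathrm{genus}(E)}$ for the class number of $E$.
With \eqref{eq:D}, they give $\vol([T])\gg2^{-O(m)}q^{\deg D/2}\gg2^{-O(m)}q^m$.
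\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:small}]
Let $\phi$ be the indicator function of the image of $U$ in $[G]$, and let $\omega$ be its integral.
We have to show that $P(\phi)>0$.
Since $G(\A_K)=G(K)U^{\max}$, the $U$-invariant functions form a space of dimension at most $I$, and $\omega\ge1/I$.

Expand $\phi$ in an orthonormal basis of pure tensors.
A non-trivial character $\chi'\circ\Nrd$ which occurs is trivial at $\infty$, whereas $\chi$ is not.
So $\chi'\ne\chi$, and its average over $[T]$ vanishes.
By Cauchy--Schwarz,
\[|P(\phi)-\omega|^2\le\omega I\max_\psi|P(\psi)|^2,\]
with $\psi$ as in Lemma \ref{lem:period}.
It thus suffices that $I^2\max|P(\psi)|^2<1$.
This quantity is $\ll C_1^m(2q)^{3m/4}q^{-m}$, which tends to $0$ with $1/m$ when $q$ exceeds an absolute constant.
\end{proof}

\section{A family of projective varieties}\label{sec:family}

\subsection{The family and its boundary}

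Let $\cX\subseteq\PP(\FF_q\oplus O_{\le n})\times Y$ be the scheme of points $((z:x),\lambda)$ such that
\begin{equation}\label{eq:family}
\Nrd(x)=z^2N,\qquad x\equiv z\lambda\bmod\fm,\qquad\Trd(x\bar\lambda)\equiv z(N+\Nrd\lambda)\bmod\fm^2.
\end{equation}
Given the second condition, the third does not depend on the lift of $\lambda$ to $O$.
For $z=1$ it follows from the first two, because $\Nrd(x-\lambda)\equiv0\bmod\fm^2$.
Let $\pi:\cX\to Y$ be the projection, $\cX_\lambda$ its fibre, and $\partial_\lambda\subseteq\cX_\lambda$ the hyperplane section $z=0$.

For odd $\nu$, the algebra $B\otimes\FF_{q^\nu}$ is a division algebra.
Hence $\partial_\lambda$ has no $\FF_{q^\nu}$-point, and
\[r_\nu(\lambda)=\#\cX_\lambda(\FF_{q^\nu}).\]
Each fibre is cut out by $n+1$ quadrics in a projective space of dimension at most $2n+O(1)$.
By (G2), the sum of its Betti numbers is bounded by a number $\beta\ll4^{3n}$.

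At a $k$-point of $\partial_\lambda$, one has $x=\fm y$, where $y=c\,vu^\perp$ has rank one and $c\,[v,\lambda u]\equiv0\bmod g$.
We identify the point with $y$, and put
\[a=\deg v,\quad b=\deg u,\quad\gamma=\deg c,\quad g_0=\gcd(c,g),\quad g_1=g/g_0,\quad m_i=\deg g_i.\]
Then $(v,u)$ is matched modulo $g_1$, and $a+b+\gamma\le d+O(1)$, where $d=n/2-m$.
Fixing $a,b,\gamma,g_0$ divides $\partial_\lambda$ into finitely many \textbf{strata}.
The symmetry $(y,\lambda)\mapsto(\bar y,\bar\lambda)$ exchanges $v$ and $u$, so in dimension counts we may assume $a\le b$.
If $W$ is a subvariety of a stratum and $\cP$ is the corresponding set of pairs, Lemma \ref{lem:basic} gives
\begin{equation}\label{eq:strata}
\dim W\le\dim\cP+\gamma-m_0+O(1),\qquad\dim\cP\le2a+(2b-m_1)_++O(1).
\end{equation}
In particular,
\begin{equation}\label{eq:dimfibre}
\dim\cX_\lambda\le\dim\partial_\lambda+1\le\max(d,2d-m)+O(1).
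\end{equation}

\subsection{Local triviality}

\begin{definition}\label{def:obstructed}
A point $y=c\,vu^\perp$ of $\partial_\lambda$ is \textbf{obstructed} if there are $e\in k[t]$ and matrices $\varphi,\varphi'\in M_2(k[t])$, both non-zero, of trace zero and of degree at most $m+C_0$, such that
\[\varphi\lambda\equiv\lambda\varphi'\bmod g,\qquad\varphi v=ev,\qquad\varphi'u=-eu.\]
The constant $C_0=O(1)$ is fixed in the next proof.
\end{definition}

Since $\lambda u\equiv sv\bmod g_1$, these equations give $e\equiv-e\bmod g_1$.
Thus $g_1$ divides $e$.

For a point $(0:x_0)$ of $\partial_{\lambda_0}$, define
\begin{align*}
&\Theta=\{\delta\in B_k:\Trd(\delta\bar x_0)=0\},&&\Psi:(B_k^0)^2\to\Theta,\quad(\xi,\xi')\mapsto\xi x_0+x_0\xi',\\
&\fg_1=\{(\xi,\xi')\in(O_k^0)^2:\xi\lambda_0+\lambda_0\xi'\equiv0\bmod\fm\},&&\fg_2=(O_{\infty,k}^0)^2.
\end{align*}

\begin{lemma}\label{lem:duality}
If the point is not obstructed, then $\Psi(\fg_1+\fg_2)=\Theta$.
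\end{lemma}

\begin{proof}
The kernel of $\Psi$ consists of the pairs for which $v$ is an eigenvector of $\xi$, and $u$ an eigenvector of $\xi'$, with the same eigenvalue.
It has dimension $3$ over $k(t)$, so $\Psi$ is onto.

Suppose that a non-zero $k$-linear form on $(B_k^0)^2$ vanishes on $\fg_1+\fg_2+\ker\Psi$.
The lattices $\fg_1$ and $\fg_2$ define a vector bundle on $\PP^1_k$, whose $H^1$ is $(B_k^0)^2/(\fg_1+\fg_2)$.
By Serre duality, the form is the residue at $\infty$ of
\[\Trd(\varphi\xi+\varphi'\xi')\,\frac{dt}{\fm}\]
for some $\varphi,\varphi'\in B_k^0$.
This differential is regular on $\A^1$ for $(\xi,\xi')\in\fg_1$, and regular at $\infty$ for $(\xi,\xi')\in\fg_2$.

Let $O^\sharp=\fP^{-1}\cap B^0$ be the dual of $O^0$.
The first condition says that $\varphi,\varphi'\in O_k^\sharp$ and $\varphi'\equiv\lambda_0^{-1}\varphi\lambda_0\bmod\fm O_k^\sharp$.
The second says that
\[\deg\Trd(\varphi\xi),\ \deg\Trd(\varphi'\xi)\le\deg\fm-2\qquad\text{for all }\xi\in O_{\infty,k}^0,\]
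so $\varphi$ and $\varphi'$ have degree at most $m+O(1)$.

Neither of them is zero.
Otherwise, dividing the other by $\fm$ gives a non-zero $\psi\in O_k^\sharp$ with $\deg\Trd(\psi\xi)\le-2$ for all $\xi\in O^0_{\infty,k}$.
These conditions are linear and defined over $\FF_q$, so we may take $\psi\in O^\sharp$.
Then $0\ne\Nrd(\psi)\in f^{-1}R$, whence $\|\psi\|\ge-2$.
But for $\xi=t^{-\lceil\|\psi\|/2\rceil}\bar\psi$, the trace has degree $\lfloor\|\psi\|/2\rfloor\ge-1$, a contradiction.

As $\ker\Psi$ is a $k(t)$-subspace, $\Trd(\varphi\xi+\varphi'\xi')$ vanishes on it.
Taking $\xi,\xi'$ nilpotent shows that $\varphi v=ev$ and $\varphi'u=e'u$ for some $e,e'$.
Taking them with eigenvalue $1$ on $v$ and $u$ gives $2e+2e'=0$.
The integral matrices $f\varphi$ and $f\varphi'$ then show that the point is obstructed, for a suitable $C_0$.
\end{proof}

\begin{proposition}\label{prop:ula}
The morphism $\pi$ is universally locally acyclic in a neighbourhood of every unobstructed point of $\partial_{\lambda_0}$.
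\end{proposition}

\begin{proof}
Let $(A,\fn)$ be a complete Noetherian local $k$-algebra with residue field $k$, and let $J\subseteq\fn$ be an ideal.
Let $\lambda_1,\lambda_2\in Y(A)$ reduce to $\lambda_0$ and be congruent modulo $J$.
We claim that for every solution $(z,x)$ of \eqref{eq:family} over $A$, with parameter $\lambda_1$ and reducing to $(0,x_0)$, there is a solution $(z,x')$ with parameter $\lambda_2$ and $x'\equiv x\bmod J$.

Put $J_j=J\fn^j$.
We construct $w,w'\in O\otimes A$ and $w_\infty,w'_\infty\in O_\infty\otimes A$, all congruent to $1$ modulo $J$, such that modulo $J_j$:
\begin{enumerate}
\item[(i)] $\Nrd(ww')=\Nrd(w_\infty w'_\infty)=1$;
\item[(ii)] $w\lambda_1w'\equiv\lambda_2\bmod\fm$;
\item[(iii)] $wxw'=w_\infty xw'_\infty$.
\end{enumerate}
For $j=0$, take all four equal to $1$.
To pass from $j$ to $j+1$, work modulo $J_{j+1}$, and let $J'=J_j/J_{j+1}$, which is killed by $\fn$.

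First add an element of $O\otimes J'$ to $w$ to obtain (ii).
Taking norms in (ii) shows that $\Nrd(ww')\equiv1\bmod\fm$.
We can therefore obtain (i), and keep (ii), by adding a scalar in $\fm R\otimes J'$ to $w$ and a scalar to $w_\infty$.
The two sides of (iii) now have the same norm, so their difference lies in $\Theta\otimes_k J'$.
By Lemma \ref{lem:duality}, we can cancel it by adding an element of $\fg_1\otimes_k J'$ to $(w,w')$ and an element of $\fg_2\otimes_k J'$ to $(w_\infty,w'_\infty)$.
This does not affect (i) or (ii).

By (iii), the element $wxw'$ lies in $O_{\le n}\otimes A/J_j$.
By (i) and (ii), it satisfies \eqref{eq:family} with parameter $\lambda_2$.
These elements are compatible as $j$ grows, and their limit $x'$ proves the claim.

Now let $A$ and $A'$ be the complete local rings of $\cX_k$ and of $\cX_{\lambda_0}\times Y_k$ at the given point.
Apply the claim to their universal points, with $J$ generated by the maximal ideal of $\lambda_0$.
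This gives homomorphisms $A'\to A$ and $A\to A'$ over $Y_k$ which are the identity modulo $J$, and hence surjective.
A surjective endomorphism of a Noetherian ring is injective, so both are isomorphisms.
We conclude by (G4).
\end{proof}

\section{The dimension of the obstructed locus}\label{sec:dim}

\subsection{Short vectors}

A \textbf{short vector} for $\lambda\in Y(k)$ is a non-zero $y\in O_k$ with $\|y\|\le m/13$ and $\Trd(y\bar\lambda)\equiv0\bmod g$.
We call $\lambda$ \textbf{admissible} if $\mu(\lambda)>m/4$, and $\lambda$ either lies in $Y(\FF_q)$ or has no short vector.
In this section $m$ is large and $n\le9m/2$.

Suppose that an admissible $\lambda$ has a short vector of rank one.
By Lemma \ref{lem:basic}(1), the short vectors span over $k(t)$ a space of dimension at most $2$.
This space is defined over $K$, where $\Nrd$ is anisotropic.
So it is a plane with exactly two isotropic lines, which Frobenius exchanges.
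Let $y_1,y_2$ be conjugate short vectors spanning them, with images $v_i$ and kernels $u_i$.
As $B$ has no proper non-zero one-sided ideal, Frobenius fixes neither $y_1B_k$ nor $B_ky_1$.
Therefore $[v_1,v_2]\ne0$ and $[u_1,u_2]\ne0$.

Let $Z_i\subseteq\partial_\lambda$ be the closed set of points with image $v_i$ or kernel $u_i$.
If there is no short vector of rank one, put $Z_1=Z_2=\emptyset$.

\begin{lemma}\label{lem:Z}
Frobenius exchanges $Z_1$ and $Z_2$, and $\dim(Z_1\cap Z_2)\le m/2$.
\end{lemma}

\begin{proof}
The first assertion is clear.
Up to exchanging the indices, a point of the intersection has the form $c\,v_1u_2^\perp$.
The pair $(v_2,u_2)$ is matched at all but $m/26+O(1)$ roots of $g$, and $\deg[v_1,v_2]\le m/13+O(1)$.
So $[v_1,\lambda u_2]$ vanishes at no more than $3m/26+O(1)$ roots of $g$, and $c$ must vanish at the others.
As $\deg c\le5m/4+O(1)$, the bound follows.
\end{proof}

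\begin{proposition}\label{prop:dim}
There is an absolute constant $0<\eta_0<1/4$ with the following property.
If $m$ is large, $n\le(4+\eta_0)m$ and $\lambda$ is admissible, then the obstructed points of $\partial_\lambda$ outside $Z_1\cup Z_2$ form a set of dimension at most $(1-\eta_0)m$.
\end{proposition}

\subsection{Two lemmas on matched pairs}

We shall argue by contradiction, using a sequence of counterexamples.
Accordingly, in this subsection $(k,g,\lambda)$ runs through a sequence.
Each $k$ is algebraically closed of odd characteristic, $g\in k[t]$ is squarefree of degree $m\to\infty$, and $\lambda\in\GL_2(k[t]/g)$ satisfies $\liminf h(\lambda)/m>0$.
All other objects depend on the term of the sequence, and we pass to subsequences freely.
A divisor of $g$ is \textbf{large} if its degree is $m-o(m)$.

To a pair matched modulo $g_1$, with $\lambda u\equiv sv$, we attach the module
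\[L(v,u)=\{(P,P')\in k[t]^2:s^2P\equiv\det(\lambda)P'\bmod g_1\}.\]

\begin{lemma}\label{lem:pairs}
Let $\cP$ be a variety of pairs matched modulo a large divisor $g_1$, on which $\deg v$ and $\deg u$ are constant and at most $b$.
Assume that $b\le m/2+o(m)$ and $\dim\cP\ge2b-o(m)$, and that one of the following holds:
\begin{enumerate}
\item[(a)] $\limsup b/m<1/2$;
\item[(b)] for all $(v,u)\in\cP$, the module $L(v,u)$ has a non-zero element of degree $o(m)$, uniformly in $(v,u)$.
\end{enumerate}
Then $b=o(m)$.
\end{lemma}

\begin{proof}
Suppose that $b/m$ tends to a positive limit.
We may take $\cP$ irreducible.

We first show that (a) implies (b).
A tangent vector $(\dot v,\dot u)$ at a point of $\cP$ satisfies $[\dot v,\lambda u]+[v,\lambda\dot u]\equiv0\bmod g_1$.
Substituting $\lambda u\equiv sv$ gives
\[([v,\dot v],[u,\dot u])\in L(v,u).\]
This element has degree at most $2b$, and it vanishes only if $\dot v\in kv$ and $\dot u\in ku$.
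So the elements of degree at most $2b$ in $L(v,u)$ form a space of dimension at least $2b-o(m)$.
If both vectors of a reduced basis had degree at most $2b$, that dimension would be $4b+2-\deg g_1$, which (a) excludes.
Hence the first basis vector has degree $o(m)$.

Now assume (b).
The short elements $(P,P')$ range over a space of dimension $o(m)$.
One of them therefore lies in $L(v,u)$ for a set of pairs of dimension at least $2b-o(m)$.
We have $P\ne0$, since otherwise $g_1$ would divide $P'$.
Let $g_2$ be the large divisor obtained by removing the roots of $P$ from $g_1$, and let $m_2=\deg g_2$.
Then $s^2$ is determined modulo $g_2$, which leaves finitely many choices for $s$.
So for some unit $s_0$, the elements of degree at most $b$ in
\[\Lambda=\{(v,u)\in k[t]^4:\lambda u\equiv s_0v\bmod g_2\}\]
form a space of dimension at least $2b-o(m)$.

Let $(v^i,u^i)$ be a reduced basis of $\Lambda$, with degrees $\kappa_1\le\dots\le\kappa_4$ of sum $2m_2$.
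An element $(v,0)\ne0$ of $\Lambda$ has degree at least $m_2$.
Eliminating $u$ from the first three basis vectors by Cramer's rule thus gives $\kappa_1+\kappa_2+\kappa_3\ge m_2$.
Likewise, $\kappa_1+\kappa_2\ge m_2$ if $u^1,u^2$ are dependent, or if $v^1=v^2=0$.
In the remaining case, the product of the matrix $(v^1\ v^2)$ with the adjugate of $(u^1\ u^2)$ is non-zero and congruent modulo $g_2$ to a multiple of $\lambda$.
Multiplying it by $g/g_2$, we see that $\kappa_1+\kappa_2\ge h(\lambda)-o(m)$, and this bound holds in all cases.
Hence
\[2b-o(m)\le\sum_i(b+1-\kappa_i)_+\le\max\{b,\ 2b-h(\lambda),\ 3b-m,\ 4b-2m\}+o(m).\]
Each term in the maximum is smaller than $2b$ by a positive multiple of $m$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:nilp}
Let $\mathcal N$ be an irreducible variety of pairs $(\varphi,\varphi')$ of nilpotent matrices of degree at most $m+o(m)$, with $\varphi\lambda\equiv\lambda\varphi'\bmod g$.
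Assume that $\dim\mathcal N\ge m-o(m)$.
Then at a general point, $\varphi$ and $\varphi'$ are non-zero, and their kernels form a pair $(v,u)$ of degree $o(m)$ which is matched modulo a large divisor.
\end{lemma}

\begin{proof}
Each of $\varphi,\varphi'$ determines the other up to $o(m)$ parameters, so neither vanishes identically.
Write $\varphi=Pvv^\perp$ and $\varphi'=P'uu^\perp$.
Shrink $\mathcal N$ so that $a=\deg v$, $b=\deg u$ and $g_0=\gcd(P,g)=\gcd(P',g)$ are constant.
By symmetry, assume $a\le b$.
Put $g_1=g/g_0$ and $m_i=\deg g_i$.
The congruence says that $(v,u)$ is matched modulo $g_1$, and that $(P',P)\in L(v,u)$.

Let $\cP$ be the variety of these pairs.
As $P'$ is a non-zero multiple of $g_0$ of degree at most $m-2b+o(m)$, we have $2b\le m_1+o(m)$.
By Lemma \ref{lem:basic}(2),
\[m-o(m)\le\dim\cP+(m-2b-m_0)+o(m),\qquad\dim\cP\le2a+o(m).\]
Hence $m_0=o(m)$, $b-a=o(m)$ and $\dim\cP\ge2b-o(m)$.
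We may assume that $b/m$ converges.
If the limit is less than $1/2$, condition (a) of Lemma \ref{lem:pairs} holds.
If it is $1/2$, then $(P',P)$ has degree $o(m)$, and condition (b) holds.
In both cases $b=o(m)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dim}}

Suppose that no $\eta_0$ works.
For each integer $j\ge5$, take a counterexample for $\eta_0=1/j$, with $m$ so large that all the quantities $O(1)$ are at most $m/j$.
We obtain a sequence with $h(\lambda)\ge m/8-o(m)$.
It comes with irreducible varieties $W$ of dimension at least $m-o(m)$, each contained in a stratum, consisting of obstructed points and disjoint from $Z_1\cup Z_2$.
Let $\cP$ be the corresponding set of pairs.
We have $a+b+\gamma\le m+o(m)$, and we may assume that $a\le b$ and that $b/m$ converges.

\paragraph{Step 1: $\gamma=o(m)$.}
If $2b>m_1$, then \eqref{eq:strata} gives $\dim W\le2a+2b+\gamma-m+o(m)\le m-\gamma+o(m)$, as wanted.

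If $2b\le m_1$, it gives $\dim W\le m-(b-a)-m_0+o(m)$.
So $b-a$ and $m_0$ are $o(m)$, and $\dim\cP\ge m-\gamma-o(m)\ge2b-o(m)$.
If $\lim b/m<1/2$, then $b=o(m)$ by Lemma \ref{lem:pairs}.
In that case $fg_0\,vu^\perp$ is a short vector, and $W$ meets $Z_1\cup Z_2$, which is excluded.
Hence $a$ and $b$ are $m/2+o(m)$, and again $\gamma=o(m)$.

It follows that $g_1$ is large, that $\dim\cP\ge m-o(m)$, and that $a\le m/2+o(m)$.

\paragraph{Step 2: there is a vector $y_1$ as above with $\|y_1\|=o(m)$.}
Let $\cR$ be the affine cone of triples $(\varphi,\varphi',e)$, where $\varphi,\varphi'$ have trace zero and degree at most $m+C_0$, and
\[\varphi\lambda\equiv\lambda\varphi'\bmod g,\qquad\det\varphi=\det\varphi'=-e^2,\qquad g_1\mid e.\]
The polynomial $e$ ranges over a space of dimension $o(m)$.
Every point of $W$ is obstructed by some triple in $\cR$, and that triple determines $v$ and $u$ up to constants.
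So there is an irreducible variety $\cC\subseteq\cR$ of dimension at least $m-o(m)$, each point of which obstructs a point of $W$.

Take a component of $\cR$ containing $\cC$.
It is a cone, so by Krull's theorem its intersection with $e=0$ has dimension at least $m-o(m)$.
Lemma \ref{lem:nilp} now provides a pair of degree $o(m)$ which is matched modulo a large divisor.
This pair gives a short vector $y_1$ of rank one with $\|y_1\|=o(m)$.
Hence $\lambda\in Y(\FF_q)$, and the conjugate vector $y_2$ also satisfies $\|y_2\|=o(m)$.

\paragraph{Step 3: a general $\varphi$ in $\cC$ preserves $v_1$ or $v_2$.}
Consider the matrices $V=(v_1\ v_2)$ and $V'=(u_1\ u_2)$, of degree $o(m)$, and put $\Delta=\det V\det V'\ne0$.
There is a large divisor $g^+$, prime to $\Delta$, modulo which $\lambda^+=V^{-1}\lambda V'$ is diagonal.
We have $h(\lambda^+)\ge h(\lambda)-o(m)$, because a representative $x$ of $\lambda^+$ gives the representative $(g/g^+)Vx\overline{V'}$ of $\lambda$.

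The map
\[(\varphi,\varphi',e)\mapsto(\Delta V^{-1}\varphi V,\ \Delta V'^{-1}\varphi'V',\ \Delta e)\]
embeds $\cC$ in a cone $\cR^+$.
This cone is defined like $\cR$, but for $(\lambda^+,g^+)$, with degrees at most $m+o(m)$, and with the last coordinate in a fixed space of dimension $o(m)$.
The diagonal torus $\Gm$ acts on $\cR^+$ by simultaneous conjugation.
Let $\cC^+$ be a component of $\cR^+$ containing the image of $\cC$.
It is a $\Gm$-stable cone.

Suppose that a general $\varphi$ preserves neither $v_1$ nor $v_2$.
Then a general point of $\cC^+$ has non-zero coordinates of both positive and negative weight, so its orbit is closed.
The affine quotient $\cC^+/\!/\Gm$ is therefore an irreducible cone of dimension $\dim\cC^+-1$.
The coefficients of $e$ are invariant functions, and by Krull's theorem their zero locus in the quotient has dimension at least $m-o(m)$.
The quotient map is surjective.
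So $\cC^+$ contains an irreducible variety of nilpotent pairs, of dimension at least $m-o(m)$, none of which maps to the vertex of the quotient.

By Lemma \ref{lem:nilp}, the kernels $(v,u)$ of a general such pair have degree $o(m)$, and are matched for $\lambda^+$ modulo a large divisor.
The two off-diagonal matrix units are orthogonal to $\lambda^+$.
By Lemma \ref{lem:basic}(1), the matrix $vu^\perp$ lies in their span, and having rank one, it is a multiple of one of them.
The two nilpotent matrices are then both strictly upper triangular or both strictly lower triangular.
Such a point maps to the vertex, a contradiction.

\paragraph{Step 4: conclusion.}
Say that a general $\varphi$ in $\cC$ preserves $v_1$.
It also satisfies $\varphi v=ev$, where $v$ is not proportional to $v_1$, because $W$ avoids $Z_1$.
So $e\ne0$, and $\varphi+e=c'\,vv_1^\perp$ for some $c'\in k[t]$.
Taking traces gives $2e=c'\,[v_1,v]$.

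Given $e$, there are thus finitely many choices for $[v_1,v]$ up to a constant.
Each determines $v$ up to adding a multiple of $v_1$, which leaves at most $a+1$ parameters.
These data determine $\varphi$, and then $\varphi'$ up to $o(m)$ parameters.
Hence $\dim\cC\le a+o(m)\le m/2+o(m)$, a contradiction. \qed

\section{Residue classes of large height}\label{sec:large}

Put $\eta=\eta_0/8$.
In this section, $m$ is large and $(4-\eta)m\le n\le(4+\eta)m$.
By \eqref{eq:dimfibre}, the fibres of $\pi$ have dimension at most $d_0=(1+\eta)m+O(1)$.
Let $s_0=(1-\eta_0)m+2$, and fix an integer $i_0>d_0+s_0+1$ with
\[i_0=(2-7\eta)m+O(1).\]

\subsection{Cohomology in high degrees}

Let $\Sigma\subseteq\cX_k$ be the complement of the largest open set on which $\pi$ is universally locally acyclic.
It is closed and stable under Frobenius.

\begin{lemma}\label{lem:Sigma}
Let $\lambda$ be admissible.
If $\lambda$ has no short vector, then $\dim\Sigma_\lambda\le s_0$.
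If $\lambda\in Y(\FF_q)$, there is a Frobenius-stable closed set $\Sigma'\subseteq\Sigma_\lambda$ of dimension at most $s_0$, whose complement is the disjoint union of two open sets exchanged by Frobenius.
\end{lemma}

\begin{proof}
Let $W$ be a component of $\Sigma_\lambda$ with $\dim W>s_0$.
Every component of $W\cap\partial_\lambda$ has dimension at least $\dim W-1$, and consists of obstructed points by Proposition \ref{prop:ula}.
By Proposition \ref{prop:dim}, it lies in $Z_1\cup Z_2$.
This proves the first assertion.

By (G5) and Lemma \ref{lem:Z}, the set $W\cap\partial_\lambda$ lies entirely in one of the $Z_i$.
Let $\Sigma_i$ be the union of the components $W$ for which it lies in $Z_i$.
Frobenius exchanges $\Sigma_1$ and $\Sigma_2$.
Their intersection meets $\partial_\lambda$ inside $Z_1\cap Z_2$, so it has dimension at most $m/2+1$.
Let $\Sigma'$ be the union of $\Sigma_1\cap\Sigma_2$ and the components of dimension at most $s_0$.
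\end{proof}

Let $Y^\circ\subseteq Y$ be the open set of points with $\mu(\lambda)>m/4$ and no short vector.
It is defined over $\FF_q$.

\begin{lemma}\label{lem:lisse}
For $i>i_0$, the restriction of $R^i\pi_*\Ql$ to $Y^\circ$ is lisse, and it extends to a lisse sheaf $\cL^i$ on $Y$.
\end{lemma}

\begin{proof}
Take a trait mapping to $Y_k^\circ$, centred at a closed point.
By (G3) and Lemma \ref{lem:Sigma}, the specialisation map along it is an isomorphism in degrees $i>d_0+s_0+1$.
As this holds for all such traits, the sheaf is lisse on $Y^\circ$.

By (G1), it remains to see that $Y\setminus Y^\circ$ has codimension at least $2$.
The non-zero $y$ with $\|y\|\le m/13$ depend on $2m/13+O(1)$ parameters.
Each is non-zero at all but $m/26+O(1)$ roots of $g$, and at each such root, orthogonality to $y$ is a non-trivial condition on $\lambda$.
So the points with a short vector have codimension at least $21m/26-O(1)$.
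The non-zero $x$ with $\|x\|\le m/4$ depend on $m/2+O(1)$ parameters.
Each determines $\lambda$ up to sign at all but $m/8+O(1)$ roots.
So the points of height at most $m/4$ have dimension at most $7m/8+O(1)$, whereas $\dim Y>3m$.
\end{proof}

Let $\cL=\sum_{i>i_0}(-1)^i\cL^i$, and write $\cL(\lambda)$ for its Frobenius trace at $\lambda$.

\begin{lemma}\label{lem:compare}
If $\lambda\in Y(\FF_q)$ and $\mu(\lambda)>m/4$, then $|r_1(\lambda)-\cL(\lambda)|\le2\beta q^{(i_0+1)/2}$.
\end{lemma}

\begin{proof}
Since $Y$ is smooth, there is a map $\Spec\FF_q[[\tau]]\to Y$ sending the closed point to $\lambda$ and the generic point into $Y^\circ$.
Let $\sigma$ be a lift of the geometric Frobenius to the Galois group of $\FF_q(\!(\tau)\!)$.
For $i>i_0$, its trace on the cohomology $H^i(X_\xi)$ of the generic fibre is $\cL^i(\lambda)$.

The complex $R\Phi$ is supported on $\Sigma_\lambda$.
By (G3) and excision, for $i>i_0$ we have
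\[H^i(\cX_\lambda,R\Phi)=H^i_c(\Sigma_\lambda\setminus\Sigma',R\Phi).\]
By Lemma \ref{lem:Sigma}, this is a direct sum of two subspaces exchanged by $\sigma$.
The trace of $\sigma$ on it is therefore zero.

Now take the alternating sum of traces in the exact sequence of (G3), starting at $H^{i_0+1}(\cX_\lambda)$.
It shows that $\sum_{i>i_0}(-1)^i\operatorname{tr}(\sigma\mid H^i(\cX_\lambda))$ differs from $\cL(\lambda)$, up to sign, by the trace on a subspace of $H^{i_0+1}(\cX_\lambda)$.
By (G1), this trace and the contribution of the degrees $i\le i_0$ to $r_1(\lambda)$ are each at most $\beta q^{(i_0+1)/2}$.
\end{proof}

\begin{lemma}\label{lem:constant}
For all $\lambda,\lambda'\in Y(\FF_q)$, one has $|\cL(\lambda)-\cL(\lambda')|\le2\beta q^{i_0/2}$.
\end{lemma}

\begin{proof}
Let $\epsilon$ be the quadratic character of the Galois group of $\FF_q$.
On $Y\times Y$, consider the virtual lisse sheaf
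\[\mathcal E=(\mathrm{pr}_1^*\cL-\mathrm{pr}_2^*\cL)\otimes(1-\epsilon).\]
Its trace over $\FF_{q^\nu}$ is zero for even $\nu$.
For odd $\nu$ and $\lambda,\lambda'\in Y^\circ(\FF_{q^\nu})$, it differs from $2(r_\nu(\lambda)-r_\nu(\lambda'))$ by at most $4\beta q^{\nu i_0/2}$.
Since $n+2-\dim Y\le i_0$, Lemma \ref{lem:variance} shows that the mean square of the trace on $(Y^\circ\times Y^\circ)(\FF_{q^\nu})$ is $O(q^{\nu i_0})$ as $\nu\to\infty$, with all the other data fixed.

Write $\mathcal E=\sum n_j\mathcal F_j$, with $n_j\ne0$ and the $\mathcal F_j$ distinct and irreducible, hence pure.
They remain distinct and irreducible on $Y^\circ\times Y^\circ$.
Let $w$ be their largest weight.
By the trace formula and \cite{Del}, the mean square divided by $q^{\nu w}$ equals, up to $o(1)$,
\[\sum n_in_j\operatorname{tr}\bigl(\mathrm{Frob}^\nu\mid(\mathcal F_i\otimes\mathcal F_j^\vee)_{\pi_1^{\mathrm{geom}}}\bigr),\]
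where the sum is over the constituents of weight $w$.
The eigenvalues here have modulus $1$, and by Schur's lemma the eigenvalue $1$ has multiplicity $\delta_{ij}$.
The Ces\`aro mean over $\nu$ is therefore $\sum n_j^2>0$, which forces $w\le i_0$.

Finally, $\sum|n_j|\operatorname{rank}\mathcal F_j\le4\beta$.
Evaluating $\mathcal E$ at $(\lambda,\lambda')$ gives the lemma.
\end{proof}

\subsection{Strong approximation}

\begin{theorem}\label{thm:main}
There are absolute constants $q_0$ and $\eta>0$ such that, for odd $q\ge q_0$ and $O$ as above, there is a constant $C$ with the following property.
Let $g$ be irreducible of degree $m\ge C$, let $N$ be prime to $gf$, and let $\lambda\in O$ satisfy $\Nrd(\lambda)\equiv N\bmod gf$.
If
\[4m-\min(\mu(\lambda),\eta m)+C\le\deg N\le(4+\eta)m,\]
then there is $x\in O$ with $\Nrd(x)=N$ and $x\equiv\lambda\bmod gf$.
\end{theorem}

\begin{proof}
If $\mu(\lambda)\le m/4$, this is Proposition \ref{prop:small}.
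Assume that $\mu(\lambda)>m/4$.

By Lemma \ref{lem:variance}, the number of $\lambda'\in Y(\FF_q)$ with $r_1(\lambda')<\rho_1/2$ is $\ll4^nq^{6m-n}\le4^{5m}q^{(2+\eta)m}$.
The number of those with $\mu(\lambda')\le m/4$ is $\ll q^{m/2}$.
For $q_0$ and $m$ large, there is thus a point $\lambda'$ with $\mu(\lambda')>m/4$ and $r_1(\lambda')\ge\rho_1/2\gg q^{(1-\eta)m}$.
By Lemmas \ref{lem:compare} and \ref{lem:constant},
\[|r_1(\lambda)-r_1(\lambda')|\le6\beta q^{(i_0+1)/2}\ll4^{15m}q^{(1-7\eta/2)m}.\]
If $q_0^{5\eta/2}>4^{15}$ and $m$ is large, this is less than $r_1(\lambda')$.
Hence $r_1(\lambda)>0$.
\end{proof}

\section{Diameters of congruence quotients}\label{sec:examples}

\subsection{Lattices in products of trees}

Let $S$ be a non-empty finite set of monic primes of $R$ different from $f$.
If $\deg f=2$, let $\Gamma=O[S^{-1}]^\times/R[S^{-1}]^\times$.
If $\deg f=1$, let $\Gamma$ be the subgroup of that quotient formed by the classes of elements which are scalar modulo $\fP$.
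In both cases, $\Gamma$ acts regularly on the vertices of the product of the Bruhat--Tits trees at the primes of $S$ (cf.\ \cite[Sections 6.1 and 6.2]{Vast}).

An element $\gamma\in\Gamma$ has a representative $x\in O$ which is not divisible by a non-constant polynomial.
Its norm is $c\prod_{p\in S}p^{k_p}$, where $c\in\FF_q^\times$ and $k_p$ is the distance by which $\gamma$ moves the base vertex of the tree at $p$.
The \textbf{length} of $\gamma$ is $\|x\|=\sum k_p\deg p$.
It is the word length when all the primes in $S$ have degree $1$.

For a monic irreducible $g\notin S\cup\{f\}$, let $\Gamma_g$ be the image of $\Gamma$ in $\PGL_2(R/g)$.
It contains $\PSL_2(R/g)$ by strong approximation, so $\log_q|\Gamma_g|=3\deg g+O(1)$.

\begin{theorem}\label{thm:lattices}
Let $q\ge q_0$ be odd.
There is a constant $C$, depending on $O$ and $S$, such that for every $g$ of degree $m$, each $\lambda\in\Gamma_g$ is the image of an element of length at most $4m-\min(\mu(\lambda),\eta m)+C$.

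In particular, for $0\le j<\eta m-C$, at most $O(q^{2j})$ elements of $\Gamma_g$ have no preimage of length less than $4m-j$.
Each of them is the reduction of a quaternion $x\in O$ with $\|x\|\le j+C$.
\end{theorem}

\begin{proof}
After enlarging $C$, we may assume that $m$ is large.
Let $x_1\in O$ represent a preimage of $\lambda$.
Choose $s\in R[S^{-1}]^\times$ so that $N=s^2\Nrd(x_1)$ is a polynomial whose degree exceeds the lower bound in Theorem \ref{thm:main} by a bounded amount.
That theorem provides $x\in O$ with $\Nrd(x)=N$ and $x\equiv sx_1\bmod gf$.
The class of $x$ lies in $\Gamma$, maps to $\lambda$, and has length at most $\deg N$.

An element as in the second assertion has height at most $j+C$, and $|O_{\le j+C}|\ll q^{2j}$.
\end{proof}

\begin{remark}
Suppose that all the primes in $S$ have degree $1$.
The Cayley graph of $\Gamma_g$ is the $1$-skeleton of a finite quotient of the product of trees, and its diameter is at most $\frac43\log_q|\Gamma_g|+O(1)$.
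For $\deg f=1$, these are quotients of the kind studied in \cite{RSV}.
For $\deg f=2$, they come from the new family of \cite{Vast}.
\end{remark}

\subsection{Morgenstern's graphs}

Take $f=t-1$ and $S=\{t\}$.
The Cayley graph $X_g$ of $\Gamma_g$, for the $q+1$ generators of length $1$, is Morgenstern's graph \cite{Mor}.
The lower bound below adapts the arguments of \cite{Sar} and \cite[Section 2]{SZ}, so as to cover every irreducible modulus.

\begin{theorem}\label{thm:morg}
Let $q\ge q_0$ be odd.
There is a constant $C$ such that, for every irreducible $g$ prime to $t(t-1)$,
\[4\deg g\le\diam X_g\le4\deg g+C.\]
\end{theorem}

\begin{proof}
The upper bound is Theorem \ref{thm:lattices}.
For the lower bound, let $m=\deg g$; we may assume $q_0\ge7$.
The elements of norm $1$ in $O^\times=\FF_{q^2}^\times$, other than $\pm1$, have $(q-1)/2$ different traces.
Choose two of them, $u_1$ and $u_2$, with $\Trd(u_1)\ne\pm\Trd(u_2)$.
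Their classes lie in $\PSL_2(R/g)\leqslant\Gamma_g$.

Suppose that the class of $u_i$ has a preimage of length $k_i<4m$, for $i=1,2$.
After scaling, this preimage has a representative $x_i\in O$ with $x_i\equiv1\bmod\fP$ and $\Nrd(x_i)=t^{k_i}$.
Then $x_i\bar u_i=a_i+gy_i$ with $a_i\in R$ and $y_i\in O^0$, so that
\[t^{k_i}=a_i^2+g^2\Nrd(y_i),\qquad\deg a_i\le k_i/2,\qquad2a_i\equiv\Trd(u_i)\bmod f.\]
Moreover $y_i\ne0$, because $u_i$ is not scalar modulo $\fP$.

If $k_i$ were even, $g^2$ would divide one of the non-zero polynomials $t^{k_i/2}\pm a_i$, which have degree less than $2m$.
So $k_1$ and $k_2$ are odd, say with $k_1\ge k_2$.
Then $a_1\equiv\pm t^{(k_1-k_2)/2}a_2\bmod g^2$, and this is an equality, since both sides have degree less than $2m$.
Evaluating at $t=1$ gives $\Trd(u_1)=\pm\Trd(u_2)$, a contradiction.
\end{proof}

\end{document}
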